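\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title[Blow-up for a Logarithmically Supercritical Euler Equation]{Finite Time Blow-up for a Logarithmically Supercritical 2D Euler Equation with H\"older Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2-D Euler equations with the Biot-Savart law multiplied by $m(|D|)$. If $m$ satisfies an Osgood condition, then vorticity and forces in $C^s$ give global solutions. We prove that this fails in the whole plane when $m$ is a sufficiently large power of the logarithm: a force which is integrable in time with values in $C^s$, for every $s<1$, drives the fluid from rest to a singularity. The proof combines a cascade of weakly unstable vortex strips with a gluing lemma, which embeds one solution exactly inside another at the cost of a small H\"older force.
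\end{abstract}
\maketitle

\section{Introduction}

How much more singular can the Biot-Savart law be made before the 2-D Euler equations lose regularity? This is usually studied through the family
\begin{equation}\label{eq}
\omega_t+u\cdot\nabla\omega=f,\qquad u=m(|D|)\nabla^\perp\Delta^{-1}\omega,\qquad x\in\R^2 .
\end{equation}
Here $m\equiv1$ gives the Euler equations and $m(r)=r$ gives SQG. Chae, Constantin and Wu \cite{CCW} proved global regularity for $m$ of size $\log\log r$. Elgindi \cite{E} and Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} extended this, under mild side conditions, to all $m$ with
\begin{equation}\label{osg}
\int_2^\infty\frac{dr}{r\log r\;m(r)}=\infty .
\end{equation}
The theorem of \cite{E} is set in $C^s\cap L^2$, $0<s\le1$. That paper asks how far into the supercritical regime well-posedness extends. Whether \eqref{osg} is the true threshold is listed as open in \cite{TXX}.

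Most of the evidence on the other side of \eqref{osg} uses a boundary, following Kiselev and \v Sver\'ak \cite{KS}. On the half-plane, Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} found singular patches for small powers $m=r^\alpha$, and Zlato\v s \cite{Z} treated smooth data. Miao, Tan, Xue and Xue \cite{MTXX} found singular patches there when \eqref{osg} fails. In the whole plane, the closest result we know is due to C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM}. They prove blow-up for $m=r^\alpha$, $1<\alpha<2$, with a force that is integrable in time with values in a well-posedness class. Their equations are more than a full derivative away from Euler. For the Euler equations themselves, it is not known whether a finite energy solution in the plane attains the double exponential bound; see Chen and Zhang \cite{CZ}.

The question we take up is whether a logarithmic loss is enough to destroy regularity in the whole plane. It is.

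\begin{thm}\label{main}
Let $\gamma\ge10^5$ and $m(r)=\log^\gamma(e+r^2)$. There exist $T^*<\infty$, a force $f$, and a solution $\omega$ of \eqref{eq} on $\R^2\times[0,T^*)$ with $\omega(\cdot,0)=0$, such that:

(A) $f\in L^1([0,T^*];C^s\cap L^1)$ for every $0<s<1$;

(B) $\omega$ is bounded in $C^2\cap L^1$ on $[0,t]$ for every $t<T^*$;

(C) for every $0<s<1$,
$$\limsup_{t\to T^*}\|\omega(t)\|_{C^s}=\infty,\qquad\text{and}\qquad\int_0^{T^*}\|\nabla u\|_\infty\,dt=\infty .$$
\end{thm}

\emph{Remarks:}

(1) A force as in (A) cannot produce a singularity when \eqref{osg} holds. Indeed, it keeps $\omega$ bounded in $L^1\cap L^\infty$ and gives $\|\omega(t)\|_{C^s}\le C\exp\int_0^t\|\nabla u\|_\infty$. The logarithmic inequality and the Osgood argument of \cite{E} then apply unchanged. So, in the H\"older class of \cite{E} with forcing, global well-posedness ends between $\log\log r$ and a power of $\log r$.

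(2) The theorem does not show that \eqref{osg} is sharp, and we do not know how to remove the force. We have not tried to reduce $10^5$, but the mechanism cannot reach $\gamma\le1$.

(3) Building a singularity from nested layers, each amplified by the preceding ones, with the errors placed in a force, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CM1,CM2} and of \cite{CDLM}. In \cite{CDLM} the layers are deformed by shear, and a power-like $m$ turns this into a gain. A logarithmic $m$ needs exponential deformation at every stage, so our layers are of a different kind. We use Rayleigh's instability of a vortex strip \cite{R}, Kelvin's cat's eyes \cite{K}, Arnold's energy-Casimir method \cite{A}, and a simple form of Chemin's tangential regularity \cite{Ch}. Stability has been used before to keep a hyperbolic point alive, for instance in \cite{D,CZ}.

\section{Main Ideas of the Proof}

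\emph{Step 1:} A strip of amplitude $a$ and width $h=e^{-\rho}$ evolves at the rate $J=a\,m(1/h)\sim a\rho^\gamma$. We start from an infinite nest of parallel strips, each much narrower and weaker than the one containing it. Each strip will compress the next until the next is by far the faster of the two.

\emph{Step 2:} We perturb a strip by an exponentially small wave whose wavenumber lies just inside the unstable range. In units of $J$ its amplitude $A$ grows at a small rate $\mu$, and it creates a saddle of strength $\sqrt A$ at the center of the strip. The wave can be followed until $A=\mu^{9/5}$. The saddle therefore compresses by a factor $\exp(c\mu^{-1/10})$.

\emph{Step 3:} The next strip is pressed onto the unstable manifold of the saddle. The fluid that leaves the saddle does not come back, and the part that stays becomes exponentially flat. A small force makes it exactly flat.

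\emph{Step 4:} Longer waves on a strip are strongly unstable, so Step 2 needs exact periodicity. Also, we know nothing about the filaments away from the saddle except that they are bounded. The gluing lemma deals with both problems. It makes the solution agree \emph{exactly} with a periodic one near the origin, using no regularity of either.

\emph{Step 5:} The durations of the stages are summable. Either all stages take place, or the uncontrolled filaments become singular first. Both alternatives give blow-up.

\section{Some Basic Tools}

Constants $c,C$ may depend on $\gamma$, but not on the stage of the construction. Changing the signs of $\omega$ and $f$, we write $u=K\omega=\nabla^\perp N*\omega$, where $N$ is the kernel of $m(|D|)(-\Delta)^{-1}$. A Littlewood-Paley decomposition (see \cite{BCD}) gives
\begin{equation}\label{ker}
|\nabla^jN(x)|\le C_j|x|^{-j}m(1/|x|),\qquad j\ge1 .
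\end{equation}
It also shows that $m(|D|)^{-1}$ is convolution with an $L^1$ function, because $\gamma>1$.

All transported scalars will be even, $\theta(-x)=\theta(x)$, so the origin is a fixed point. If $\theta$ is bounded, even and supported in a strip, we define $K\theta$ as the limit of the integrals over large balls centered at $0$. It is odd and has every period of $\theta$. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and write $\chi_r(x)=\chi(|x|/r)$.

\begin{lemm}\label{vel}
Let $\theta$ be even with $|\theta|\le a$. Suppose that $\theta$ is supported in a strip of width one or that $\|\theta\|_1\le a$. Then for $L\ge2$,
$$|K\theta(x)-K\theta(x')|\le CaL^{\gamma+1}\big(|x-x'|+e^{-L}\big).$$
If $|\nabla\theta|\le ae^L$, the term $e^{-L}$ may be dropped. In all cases $K\theta$ has local $C^s$ seminorm at most $C_sa$ for every $s<1$.
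\end{lemm}

\begin{proof}
Split the kernel smoothly at $|x|=e^{-L}$. The inner part contributes at most $CaL^\gamma e^{-L}$ to $K\theta$. If $|\nabla\theta|\le ae^L$, it contributes at most $CaL^\gamma$ to $\nabla K\theta$. The outer part has gradient at most $Ca+Ca\int_{e^{-L}}^1m(1/r)\,dr/r$. For the last claim take $e^{-L}=|x-x'|$.
\end{proof}

Let $\rho_0$ be large and $\rho_{n+1}=\rho_n^9$. We set
$$h_n=e^{-\rho_n},\quad R_n=e^{-\rho_n^2},\quad a_n=\rho_n^{-\gamma/2},\quad b_n=\rho_n^{-\gamma/8},\quad \eta_n=\rho_n^{-\gamma/4},$$
$$J_n=a_nm(1/h_n)\sim\rho_n^{\gamma/2},\quad\mu_n=\rho_n^{-100},\quad T_n=\rho_n^{103},\quad\tau_n=T_n/J_n .$$
We drop the index when it is fixed. The symbols $o(1)$ and $\ll$ refer to $\rho_0\to\infty$. Since $\gamma\ge10^5$,
\begin{equation}\label{par}
\rho_{n-1}J_{n-1}\tau_n\ll\eta_n,\qquad a_{n+1}\big(\rho_n^{9/2}\big)^{\gamma+1}\ll\eta_nJ_n .
\end{equation}
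The first inequality says that a strip hardly feels its predecessors during its life. The second says that the next strip is almost passive at scales above $\exp(-\rho_n^{9/2})$.

\section{The Weakly Unstable Strip}\label{strip}

In this section length, amplitude and time are measured in units of $h$, $a$ and $1/J$, and the coordinates are $(X,Y)$. The multiplier becomes $\tilde m(r)=m(r/h)/m(1/h)$. It satisfies
\begin{equation}\label{mt}
c\min(1,r^{\frac1{10}})\le\tilde m(r)\le2(1+r)^{\frac1{10}},\qquad|\tilde m(r)-1|\le C\rho^{-1}(r^{\frac1{10}}+r^{-\frac1{10}}).
\end{equation}
Let $G=\tilde m(|D|)(-\Delta)^{-1}$, and let $G_k$ be its action on functions of $Y$ at wavenumber $k$ in $X$. By \eqref{ker}, the $j$-th derivatives of the kernel of $G$ are bounded by $C_j|x|^{-j}(1+|x|^{-1/10})$.

\subsection{The Linear Problem}

Let $\epsilon_0$ be a small absolute constant. Fix a smooth even $F$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[1+\epsilon_0,\infty)$. Call an odd $C^2$ function $\kappa$ \emph{admissible} if $|\kappa'-1|\le\epsilon_0$. All estimates will be uniform over admissible $\kappa$. Put
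$$\bar\Theta=F(\kappa(Y)),\quad U=\int_0^Y\tilde m(|D|)\bar\Theta,\quad\bar\psi=-\int_0^YU,\quad V=-\bar\Theta'/U .$$
The velocity of $\bar\Theta$ is $(U,0)$. By \eqref{mt}, $U'=\bar\Theta+O(1/\rho)$ and $U$ is bounded in $C^{1,2/3}(|Y|\le3)$. So $V$ is even, nonnegative and bounded. It is supported within $C\epsilon_0$ of $Y=\pm1$ and has mass $1+O(\epsilon_0)$ near each of these points.

\begin{lemm}\label{spec}
There are $k\in(\frac12,1)$ and an even $\varphi$, with $\varphi(0)=1$ and $\varphi\sim1$ on $\operatorname{supp}V$, such that $G_k(V\varphi)=(1+\mu^2)\varphi$. The rest of the spectrum of $V^{1/2}G_kV^{1/2}$, and the spectra of $V^{1/2}G_{jk}V^{1/2}$ for $j\ge2$, lie in $[0,\frac34]$.
\end{lemm}

\begin{proof}
For $k\ge\frac12$ the kernel of $G_k$ is $e^{-k|Y|}/(2k)+O(1/\rho)$, uniformly. Hence $V^{1/2}G_kV^{1/2}$ is within $O(\epsilon_0+1/\rho)$ of a rank two operator. The latter has eigenvalues $(1\pm e^{-2k})/(2k)$, with even and odd eigenfunctions respectively. The smaller is below $2/3$ for $k\ge\frac12$. The larger exceeds $4/3$ at $k=\frac12$ and is below $2/3$ for $k\ge1$. Choose $k$ by continuity.
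\end{proof}

From now on functions are even and $2\pi/k$-periodic in $X$. Pairings and $L^p$ norms are taken over one period and $|Y|\le3$. Let $w$ have mean zero and support in $|Y|\le2$. Write $\|w\|_G^2=\la w,Gw\ra$ and $\phi=Gw$, normalized so that the $X$-average of $\phi$ vanishes at $Y=\pm1$. By \eqref{mt} and the kernel bounds,
\begin{equation}\label{norms}
\begin{gathered}
\|w\|_{H^{-1}}\le C\|w\|_G\le C\|w\|_2,\qquad\|\nabla\phi\|_2^2\le C\|w\|_G\|w\|_2,\\
\|\phi\|_\infty\le C\|w\|_2,\qquad\|\nabla\phi\|_\infty\le C\|w\|_3 .
\end{gathered}
\end{equation}
Let $\Phi_0=-\varphi(Y)\cos kX$ and $w^0=V\Phi_0/(1+\mu^2)$, so that $Gw^0=\Phi_0$. Decompose
$$w=\alpha w^0+w^\perp,\qquad\la w^\perp,\Phi_0\ra=0 .$$
Then
\begin{equation}\label{coer}
\|w\|_G^2-\int V\phi^2\ge\tfrac14\|w^\perp\|_G^2-C\mu^2\alpha^2 .
\end{equation}
For the nonzero harmonics in $X$ this is Lemma \ref{spec}. For the zero harmonic, Cauchy-Schwarz on the Fourier side bounds $\phi$ on $\operatorname{supp}V$ by $C\epsilon_0^{1/3}\|w\|_G$, with an absolute constant $C$.

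We need two more test functions. Let $\chi^e$ be an even cutoff, equal to $1$ on $\mathcal E=\{||Y|-1|\le\frac14\}$ and supported in $\{||Y|-1|<\frac12\}$. Let $\varphi_1=\chi^e\varphi/(kU)$. By Lemma \ref{spec} there is an odd solution of $\varphi_2-G_k(V\varphi_2)=\varphi_1$, and $\int V\varphi_1\varphi_2\sim1$. Put
$$\Phi_1=\varphi_1\sin kX,\qquad\Phi_2=-c_1\frac{\chi^e\varphi_2}{kU}\cos kX,$$
with $c_1\sim1$ chosen so that $\la w^0,\Phi_2\ra=1$. The $\Phi_i$ are bounded in $C^{1,2/3}$. If $w$ is supported in $\mathcal E$, then
\begin{equation}\label{chain}
\la w-V\phi,U\partial_X\Phi_1\ra=\mu^2\la w,\Phi_0\ra,\qquad\la w-V\phi,U\partial_X\Phi_2\ra=c_1\la w,\Phi_1\ra .
\end{equation}

\subsection{The Energy-Casimir Functional}

Let $\F$ be the convex function, vanishing near $-\infty$, such that $\F'(\bar\psi)=\bar\Theta$ on $|Y|\le3$ and $\F'$ is constant outside the corresponding range. Then $\F''(\bar\psi)=V$. Let $\F^*$ be its Legendre transform. For $\Theta=\bar\Theta+w$ with values in $[0,1]$, define
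$$D=\F^*(\Theta)-\F^*(\bar\Theta)-\bar\psi w,\qquad H=\int D-\tfrac12\|w\|_G^2 .$$
Since $\F''$ is bounded, $D\ge cw^2$. By Young's inequality, for any $\phi$,
\begin{equation}\label{young}
D\ge w\phi-P(\phi),\qquad P(\phi)=\F(\bar\psi+\phi)-\F(\bar\psi)-\bar\Theta\phi,
\end{equation}
with equality if $\Theta=\F'(\bar\psi+\phi)$.

We have no uniform modulus of continuity for $\F''$, so we expand in a weak sense. If $\|\phi\|_{C^1}$ is small, change variables from $Y$ to $\bar\psi+\phi$ near $Y=\pm1$. Since $U$ is Lipschitz and bounded away from zero there,
\begin{equation}\label{cov}
\Big|\int\big(\F''(\bar\psi+\phi)-V\big)\Phi\Big|\le C\|\phi\|_{C^1}\|\Phi\|_\infty+C\|\phi\|_\infty\|\Phi\|_{C^1}.
\end{equation}
In particular $\int P(\phi)=\frac12\int V\phi^2+O(\|\phi\|_\infty^2\|\phi\|_{C^1})$. With $\phi=Gw$, the estimates \eqref{norms}, \eqref{coer} and \eqref{young} give, for small $\|w\|_2$,
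\begin{equation}\label{arn}
\|w^\perp\|_G^2\le C\big(H+\mu^2\alpha^2+\|w\|_2^{8/3}\big),\qquad\|w\|_2^2\le C\big(H+\|w\|_G^2\big).
\end{equation}

Let $\epsilon=e^{-\rho^2}$. Our initial condition is
$$\Theta^{in}=\F'(\bar\psi+\phi^{in}),\qquad\phi^{in}=\epsilon(\Phi_0+\mu\Phi_1)+c_\epsilon,$$
extended by zero to $|Y|>3$. The constant $c_\epsilon$ is chosen so that $w=\Theta^{in}-\bar\Theta$ has mean zero. By \eqref{cov}, $c_\epsilon=O(\epsilon^2)$ and $\la w,\Phi\ra=\la V\phi^{in},\Phi\ra+O(\epsilon^2\|\Phi\|_{C^1})$. Moreover $\Theta^{in}\in C^2$, $|w|\le C\epsilon$ and $|\nabla\Theta^{in}|\le C$.

\begin{prop}\label{grow}
Let $\Theta=\bar\Theta+w$ be transported from $\Theta^{in}$, for a time at most $T$, by $\nabla^\perp G\Theta+v$. Assume that $v=(v^0(Y,t),0)+v'$ is odd, periodic and divergence free, and that on $|Y|\le3$
\begin{equation}\label{vhyp}
|v|+|v^0|\le\eta^{1/2},\qquad\|v'(t)\|_2\le\eta^{1/2}\sup_{t'\le t}\|w(t')\|_2 .
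\end{equation}
Let $A=\la w,\Phi_2\ra$. Then $A(0)\sim e^{-\rho^2}$. As long as $A\le\mu^{9/5}$, the function $w$ is supported in $\mathcal E$, and
\begin{gather}
c\mu A\le\dot A\le C\mu A,\qquad\|w\|_2\sim A,\label{Adot}\\
\|\nabla^\perp Gw-A\nabla^\perp\Phi_0\|_{C^1(|Y|\le1/2)}\le C\mu^{1/2}A .\label{center}
\end{gather}
\end{prop}

\begin{proof}
Let $B=\la w,\Phi_1\ra$. Initially $A\sim\epsilon$ and $B\sim\mu\epsilon$. To bound $H(0)$, use equality in \eqref{young} and $\frac12\|w\|_G^2\ge\epsilon\la w,\Phi_0\ra-\frac12\epsilon^2\la w^0,\Phi_0\ra$. This gives
$$H(0)\le\epsilon\mu B-\frac{\epsilon^2}2\int V\Phi_0^2+\frac{\epsilon^2}{2(1+\mu^2)}\int V\Phi_0^2+C\epsilon^3\le C\mu^2\epsilon^2 .$$

We argue by continuity. Assume that $A$ is increasing, $H\le\mu A^2$, $\|w\|_2\le C_1A$ and $\operatorname{supp}w\subset\mathcal E$. Since $A^{2/3}\le\mu^{6/5}$, \eqref{arn} gives $\|w^\perp\|_G\le C\mu^{1/2}A$. Hence $\alpha=A(1+O(\mu^{1/2}))$ and $\|w\|_2\le CA$, with $C$ independent of $C_1$. Estimate \eqref{center} follows, because the kernel is smooth away from the origin. Interpolation and \eqref{norms} also give
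\begin{equation}\label{half}
\|w^\perp\|_{H^{-1/2}}+\|\nabla Gw^\perp\|_2\le C\mu^{1/4}A .
\end{equation}

The integral of $\F^*(\Theta)$ is conserved, so $\dot H=-\int\Theta\,v\cdot\nabla(\bar\psi+\phi)$. We have $\int\bar\Theta\,v\cdot\nabla\bar\psi=0$ and $\int\bar\Theta v^0\partial_X\phi=0$. Thus $|\dot H|\le C\eta^{1/2}A^2$, and $H\le C\mu^2A^2$.

For $i=1,2$,
$$\frac d{dt}\la w,\Phi_i\ra=\la w-V\phi,U\partial_X\Phi_i\ra+\la w,\nabla^\perp\phi\cdot\nabla\Phi_i\ra+O(\eta^{1/2}A).$$
In the quadratic term, $\la w^0,\nabla^\perp\Phi_0\cdot\nabla\Phi_i\ra=0$, as it is the integral of a product of three first harmonics. The rest of that term is $O(\mu^{1/4}A^2)=o(\mu^2A)$ by \eqref{half}. With \eqref{chain} we obtain
$$\dot A=c_1B+o(\mu^2A),\qquad\dot B=(c_2+o(1))\mu^2A,\qquad c_2=\la w^0,\Phi_0\ra\sim1 .$$
So $B/(\mu A)$ stays between two positive constants, which is \eqref{Adot}. Finally, particles move vertically by at most $C\int A^{2/3}dt+\eta^{1/2}T=o(1)$. All the assumptions are improved.
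\end{proof}

\section{The Gluing Lemma}\label{glue}

We return to the original variables. Let $R$ be $e^{-\rho^2}$ or $e^{-\rho^2}/100$. Consider a time interval contained in $[t_0,t_0+\tau]$, where $\tau\le\frac14$. An outer scalar $\theta=\Theta+\vartheta$ and an inner scalar $\theta^*$ are transported by
$$u=Mx+K\theta+\nabla^\perp q,\qquad u^*=M^*x+K\theta^*+\nabla^\perp q^* ,$$
where $M,M^*$ are traceless matrices. The part $\Theta$ is constant on $B_{100R}$. The scalars are $C^2$ in space, and $\vartheta,\theta^*$ may jump at finitely many times. A \emph{carrier} of a scalar is a trajectory issuing from the support of its initial value or of one of its jumps.

Let $\hat\ee(t)$ be a unit vector, and let $z_1,z_2$ be the coordinates in the frame $\hat\ee,\hat\ee^\perp$. Put
$$d=|z_1|-R\Big(2-\frac{t-t_0}\tau\Big),\qquad Z_t=\{d\le0,\ |z_2|\le R\}.$$
We shall choose $M^*$ and $q$ so that $u=u^*$ on the shrinking rectangle $Z_t$. A single cutoff will not do, because $\vartheta-\theta^*$ may be rough right up to the ends of $Z_t$. We use one cutoff for each scale.

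Let $\ell_i=30R\,2^{-i}$ and $N_i=(N-c_i)\chi_{\ell_i}-(N-c_{i+1})\chi_{\ell_{i+1}}$. Here $c_0=0$, and for $i\ge1$ the constant $c_i$ makes $\int(N-c_i)\chi_{\ell_i}$ vanish. Then $\sum N_i=N$ on $B_{30R}$. Each $N_i$ is radial and supported in $B_{2\ell_i}$, it has mean zero if $i\ge1$, and
$$|\nabla^jN_i|\le C_j\ell_i^{-j}\log^{\gamma+1}(1/\ell_i)\le C_j\ell_i^{-j-1/10}.$$
Set
$$g=\chi_{10R}(\vartheta-\theta^*),\qquad\nabla^\perp W=K(\theta-\theta^*-g).$$
The function $W$ is even, and smooth on $B_{10R}$. Let $Q$ be $W$ minus its second order Taylor polynomial at $0$. To \emph{glue $\theta^*$ into $\theta$ with radius $R$} means to take
\begin{equation}\label{q}
\begin{gathered}
M^*=M+\nabla\nabla^\perp W(0),\qquad q=\chi_{4R}(q^*-Q)-q^{\rm near},\\
q^{\rm near}=\chi_{4R}\sum_{i\ge0}\chi(d/\ell_i)\,N_i*g .
\end{gathered}
\end{equation}
If $\theta$ is periodic, with period much larger than $R$, we replace $q$ by the sum of its translates. In either case
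\begin{equation}\label{mis}
u-u^*=\nabla^\perp\sum_{i\ge0}\big(1-\chi(d/\ell_i)\big)N_i*g\qquad\text{on }B_{4R}.
\end{equation}
In particular $u=u^*$ on $Z_t$.

\begin{lemm}\label{gl}
Assume the following.

(G1) On $B_{20R}$, $\vartheta$ and $\theta^*$ have the same initial value and the same jumps. The sup norms of these functions add up to at most $1$.

(G2) Suppose a carrier of $\vartheta$ or of $\theta^*$ lies in $B_{10R}\cap\{|z_1|\le3R\}$ at some time. Then throughout its past $|z_1|\le4R$ and $|z_2|\le R/2$, and $\dot d\ge R/(2\tau)$ whenever $|z_1|\ge R/2$.

(G3) $\|\vartheta\|_{L^1(B_{20R})}+\|\theta^*\|_{L^1(B_{20R})}\le e^{-\rho^3/2}$ and $|\dot{\hat\ee}|+\tau^{-1}\le R^{-1/2}$. On $B_{100R}$ we have $|u|,|u^*|\le1$ and $|u^*(x)-u^*(x')|\le R^{-1}|x-x'|^{9/10}$.

Then $\vartheta=\theta^*$ on $Z_t$. Moreover $q^{\rm near}$ has no jumps, and
$$\|q^{\rm near}\|_{C^4}+\|\partial_tq^{\rm near}\|_{C^3}\le R .$$
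\end{lemm}

\begin{proof}
Let $S_0$ be the common initial value on $B_{20R}$ and $S_1,S_2,\dots$ the common jumps. A \emph{pair} consists of the trajectories $x(t)$ of $u$ and $x^*(t)$ of $u^*$ that issue from one point $x'\in\operatorname{supp}S_j$ at the time of $S_j$. If $\Phi$ is supported in $B_{10R}\cap\{|z_1|\le3R\}$, then (G1) and (G2) give
\begin{equation}\label{lag}
\int\Phi g=\sum_j\int S_j(x')\big[\Phi(x(t))-\Phi(x^*(t))\big]dx' .
\end{equation}
A member of a pair lying in $B_{10R}\cap\{d\le0\}$ has always been in $Z_t$, where $u=u^*$. So the two members coincide, and $g=0$ on that set.

For $\ell\le R^3$, let $\delta(\ell)$ be the supremum of $|x-x^*|$ over all pairs and all times at which one member lies in $B_{10R}\cap\{d\le\ell\}$. By (G2), the members of such a pair coincided at most a time $\ell/(2R)$ earlier. Since then both have stayed in $B_{4R}\cap\{d\le2\ell/R\}$. In particular $\delta(\ell)\le\ell/R$.

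Let $\ell,\ell_i\le R^4$. Since the flows preserve area, \eqref{lag} gives
\begin{equation}\label{Ni}
|\nabla^jN_i*g|\le C\ell_i^{9/10-j}\min\big(\ell_i,\delta(\ell+2\ell_i)\big)\qquad\text{on }B_{8R}\cap\{d\le\ell\}.
\end{equation}
On $\{d\le\ell\}$, only terms with $\ell_i\le\ell$ occur in \eqref{mis}. Summing them, we get $|u-u^*|\le C\delta(3\ell)^{9/10}$ on $B_{4R}\cap\{d\le\ell\}$. Hence, for $\ell\le R^6$ and pairs as above,
$$|\dot x-\dot x^*|\le CR^{-1}\delta(6\ell/R)^{9/10},\qquad\delta(\ell)\le CR^{-2}\ell\,\delta(6\ell/R)^{9/10}.$$
Each use of the second inequality improves a bound $\delta(\ell)\le R^{-C}\ell^\beta$ to one with exponent $1+\frac9{10}\beta$, on a smaller range $\ell\le R^{C}$. The exponents tend to $10$. After finitely many steps we find an absolute constant $p$ such that
$$\delta(\ell)\le\ell^8,\qquad|\dot x-\dot x^*|\le\ell^7\qquad\text{for }\ell\le R^p .$$

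Consider a term of $q^{\rm near}$ with $4\ell_i\le R^p$. It is supported in $\{d\le2\ell_i\}$. By \eqref{Ni} its $C^4$ norm is at most $\ell_i^3$. Differentiating \eqref{lag} in time gives the same bound for the $C^3$ norm of its time derivative.

For the remaining terms we use the mass bound in (G3) and the identity $\partial_tg=-\chi_{10R}\operatorname{div}(u\vartheta-u^*\theta^*)$. Their sum is at most $R^{-C}e^{-\rho^3/2}$ in the same norms. Finally, $g$ has no jumps by (G1).
\end{proof}

\section{The Construction}\label{constr}

The construction has levels $n=0,1,2,\dots$. Level $n$ consists of an even scalar $\theta_n$ on $\R^2$, a traceless matrix $M_n(t)$ and an even stream function $q_n$. Apart from jumps at isolated times, $\theta_n$ is transported by
$$u_n=M_nx+K\theta_n+\nabla^\perp q_n .$$
For $n\ge1$ there is also a vector $\ee_n$ with $\dot\ee_n=M_n\ee_n$, which is the direction of the $n$-th strip. Level $0$ will give the solution, and each of the other levels is glued into the one before it.

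Suppose that just before a time $t_n$, in the frame of $\ee_n$,
\begin{equation}\label{prof}
\theta_n=\sum_{j\ge n}a_jF\Big(\frac{b_n}{b_j}\,\kappa_n(z_2/h_n)\Big)
\end{equation}
with $\kappa_n$ admissible. This sum converges in $C^2$. Stage $n$ goes as follows.

(a) At time $t_n$, replace the first term of \eqref{prof} by $a_n\Theta^{in}(z/h_n)$. Call this term $\Theta_n$ and the rest $\vartheta_n$; both are transported by $u_n$. From now on $\theta_n$ is periodic, with a period vector that is a fixed multiple of $\ee_n(t)$. For the moment let $q_n=0$ and $M_{n+1}=M_n+\nabla K\Theta_n(0)$. Put $\ee_{n+1}(t_n)=\ee_n(t_n)/|\ee_n(t_n)|$ and
$$h^*(t)=h_n\rho_n^{-\gamma}/|\ee_{n+1}(t)| .$$
Since $b_{n+1}/b_n=\rho_n^{-\gamma}$, this is the expected width of the next strip.

(b) At the first time $t_n'$ with $h^*=e^{-\rho_n^3}$, create $\theta_{n+1}=\chi_{20R_n}\vartheta_n$, with $q_{n+1}=0$. From then on glue $\theta_{n+1}$ into $\theta_n$ with radius $R_n$, using the direction of $\ee_{n+1}$, $t_0=t_n$ and $\tau=\tau_n$. This defines $M_{n+1}$ and $q_n$.

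(c) At the first time $t_n''$ with $h^*=e^{-\rho_n^4}$, replace $\theta_{n+1}(z_1,z_2)$ by $\theta_{n+1}(0,z_2)$, in the frame of $\ee_{n+1}$. Restart the gluing with radius $R=R_n/100$. Add to $\vartheta_n$ the periodic translates of $\chi_{20R}$ times the change in $\theta_{n+1}$.

(d) The scalar $\theta_{n+1}$ is now a function of $|\ee_{n+1}|z_2$ alone. It stays so, because its own velocity is parallel to $\ee_{n+1}$. Let $t_{n+1}$ be the first time with $h^*=h_{n+1}$.

Whenever $\theta_{n+1}$ jumps at a time $t\ge t_{n+1}$, we add to $\vartheta_n$ the translates of $\chi_{20R}$ times that jump. Thus every jump is passed down to level $0$.

We start with $t_1=0$, $\kappa_1(Y)=Y$ and $\ee_1(0)=(1,0)$. Level $0$ is not periodic. It has $M_0=0$, $\Theta_0=0$ and $\theta_0(0)=\chi_{20R_0}\theta_1(0+)$. Level $1$ is glued into it with radius $R_0$, $t_0=0$ and $\tau=\tau_0$.

\subsection{Local Well-Posedness}\label{lwp}

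Between jumps we have finitely many transport equations, coupled to ordinary differential equations. After the linear flows of the $M_n$ are undone, each scalar is periodic or compactly supported in a fixed geometry. The terms $M^*$ and $Q$ in \eqref{q} are smoothing expressions in the scalars.

The only other nonstandard term is $q^{\rm near}$. For $i\ge1$ the kernel $N_i$ annihilates affine functions. So for $0\le\beta<2$ the $i$-th term has $C^j$ norm at most $C\ell_i^{2+\beta-j}\log^{\gamma+1}(1/\ell_i)\|g\|_{C^\beta}$. Thus $g\mapsto\nabla^\perp q^{\rm near}$, like $K$, maps $L^\infty$ to $L^\infty$ and $C^\beta$ to $C^{1+\beta'}$ for $\beta'<\beta$. For $g\in C^1$ it is also a Lipschitz function of $\hat\ee$ with values in $L^\infty$.

The usual Picard iteration is therefore bounded in $C^2$ and contracts in $L^\infty$ for a short time. The solution continues while all the scalars are bounded in $C^s$ for some $s>0$. Indeed, the velocities are then Lipschitz, which bounds first the $C^1$ norms and then the $C^2$ norms.

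We shall prove by continuity that, at all levels present,
\begin{equation}\label{boot}
|M_n|\le\rho_{n-1}J_{n-1},\qquad\|q_n\|_{C^3}\le R_n^{1/2},\qquad t-t_n\le\tau_n .
\end{equation}
The jumps are estimated as they occur. Those of type (a) were estimated in Section \ref{strip}, and those of type (c) are estimated in Lemma \ref{flat}. It follows that the sup norms of the jumps of $\vartheta_n$ add up to at most $e^{-\rho_n^4/2}$. In particular $|\vartheta_n|,|\theta_{n+1}|\le2a_{n+1}$.

\section{The Flow Near the Saddle}\label{saddle}

Fix $n\ge1$, assume \eqref{boot}, and drop the index $n$. Write $\theta^*,M^*,\ee$ for $\theta_{n+1},M_{n+1},\ee_{n+1}$. Put
$$\sigma(t)=\log|\ee(t)|,\qquad r=\eta^{1/20}\le\rho^{-1250}.$$

\subsection{Growth of the Saddle}

Let $\dot{\mathcal G}=M\mathcal G$, where $\mathcal G(t_n)$ is the rotation taking $(1,0)$ to $\ee(t_n)$. The \emph{strip variables} are given by $x=h\,\mathcal G(t)(X,Y)$, with time $J(t-t_n)$ and scalars divided by $a$. By \eqref{par}, $\mathcal G$ stays within $\eta$ of a rotation.

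In these variables the term $Mx$ disappears, and $K$ becomes a convolution operator $K_t$ with $K_0=\nabla^\perp G$. Consider even periodic functions supported in $|Y|\le3$. By the kernel bounds, $K_t$ is bounded on them in $L^2$ and in $L^\infty$, and $K_t-K_0$ has norm $O(\eta)$. The same holds for derivatives taken away from the support.

Let $\bar\vartheta(Y)$ be the initial value of $\vartheta$. We apply Proposition \ref{grow} with
$$(v^0,0)=(K_t-K_0)\bar\Theta+K_t\bar\vartheta,\qquad v'=(K_t-K_0)w+K_t(\vartheta-\bar\vartheta)+\nabla^\perp q .$$
Here $|v|+|v^0|\le C\eta$. The difference $\vartheta-\bar\vartheta$ is transported with source equal to $-\bar\vartheta'$ times the vertical velocity, and $|\bar\vartheta'|\le\eta$. Therefore, apart from jumps,
$$\|\vartheta-\bar\vartheta\|_2\le C\eta\int(\|w\|_2+\|v'\|_2)\,dt .$$
The jumps and $q$ are exponentially small in $\rho^2$. They are present only after $t_n'$, when $A\ge\mu^2$ by \eqref{sig} below. As $\eta T\ll\eta^{1/2}$, hypothesis \eqref{vhyp} holds. No regularity of $\vartheta$ has been used.

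Note also that $\Theta$ is constant on $B_{h/2}$, so $|\nabla^jK\Theta|\le C_jJh^{1-j}$ on $B_{h/4}$. By \eqref{ker} and \eqref{par},
\begin{equation}\label{Mstar}
M^*=M+\nabla K\Theta(0)+O(\eta J),
\end{equation}
where the error is absent before $t_n'$. In particular $|M^*|\le CJ$.

\begin{lemm}\label{stretch}
We have $A\le\mu^{9/5}$ at all times, and
\begin{equation}\label{sig}
c\sqrt A/\mu-C\le\sigma\le C\sqrt A/\mu+C .
\end{equation}
In the original time, $\dot\sigma\ge-1/(100\tau)$. If the solution exists long enough, then $t_{n+1}\le t_n+\tau/2$.
\end{lemm}

\begin{proof}
In strip variables, write the vector $\ee$ as a multiple $\Lambda$ of $(1,p)$, so that $p(0)=0$. By \eqref{center} and \eqref{Mstar},
$$\dot p=(k^2+o(1))A+O(A)p-(1+o(1))p^2,\qquad\dot\Lambda/\Lambda=(1+o(1))p+O(A).$$
Since $A$ increases, $0\le p\le2\sqrt A$. With \eqref{Adot} this gives the upper bound in \eqref{sig}. It also gives $\dot\sigma\ge-C(A+\eta)J$ in the original time, and $A+\eta\ll1/T$.

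If $A(t)\ge\mu^2$, then $\dot p\ge cA(t)-2p^2$ on $[t-1/\mu,t]$. So $\int p\ge c\sqrt{A(t)}/\mu$, which is the lower bound.

Up to time $t_{n+1}$ we have $\sigma\le\rho^9$. Hence $A\le C\mu^2\rho^{18}\ll\mu^{9/5}$. By \eqref{Adot} this can last only for a time $C\rho^2/\mu\ll T$. After $t_{n+1}$, the remaining time is at most $\tau_{n+1}\le1/J$, so $A$ changes by a factor $1+o(1)$.
\end{proof}

\subsection{The Filaments Do Not Return}

We enlarge the set of carriers of $\vartheta$ to include all trajectories starting in $|Y|\le2\rho^{-\gamma}$. Any carrier created by a jump starts within $40R_n$ of a period point.

\begin{lemm}\label{noreturn}
All carriers of $\vartheta$ stay in $|Y|\le\frac12$. A carrier that lies in $B_{r^3h/2}$ at some time has been in $B_{3rh}$ throughout its past.
\end{lemm}

\begin{proof}
We use strip variables, and let $|X|$ denote the distance to $\frac{2\pi}k\mathbb Z$. Put $\beta(X)=1-\cos kX\sim|X|^2$. By \eqref{center} and oddness, in $|Y|\le\frac12$,
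$$\dot X=U(Y)+O(A|X|+A|Y|+\eta),\qquad\dot Y=A\beta'(X)+O(\mu^{1/2}A|X|+A|Y|+\eta).$$
Let $E=-\bar\psi(Y)-A\beta(X)$, so that $Y^2\le C(A|X|^2+E_+)$. Then
\begin{align*}
\dot E&=-\dot A\beta+O\big(\mu^{1/2}A|X||Y|+AY^2+A^2|X|^2+\eta\big)\\
&\le-c\mu A|X|^2+C\mu^{1/2}A^{1/2}E_++C\eta .
\end{align*}
A carrier starts with $E\le\eta$, and $\int\mu^{1/2}A^{1/2}dt=o(1)$. Hence $E\le C\eta T$ and $|Y|\le C\sqrt A|X|+C\sqrt{\eta T}$. This proves the first claim.

Integrating again gives $\mu\int^tA|X|^2\le C\eta T+C|X(t)|^2$. If $|X(t)|\le r^3$, the right side is at most $Cr^6$. Suppose that $|X|\ge r$ at an earlier time. Then the carrier has crossed the region $r/2\le|X|\le r$, at speed at most $C\sqrt A+C\sqrt{\eta T}$. So $\int\sqrt A\ge cr$ over the crossing. By Cauchy-Schwarz, $\int A|X|^2\ge cr^4/T$. This is impossible, since $r^2\ll\mu/T$.
\end{proof}

\subsection{The Shape of the Next Strip}

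Let $L=\rho^{9/2}$. We claim that up to time $t_n''$,
\begin{equation}\label{lip}
|\nabla\vartheta|,\ |\nabla\theta^*|\le a_{n+1}e^L .
\end{equation}
While this holds, Lemma \ref{vel} and \eqref{par} give $|\nabla K\vartheta|,|\nabla K\theta^*|\le\eta J$.

Consider a tangent vector $(\delta X,\delta Y)$ along a carrier of $\vartheta$, in strip variables. The derivative $\partial_Y\dot X$ is bounded, and the other entries of the velocity gradient are $O(A+\eta)$. With $\nu=\sqrt A+1/T$, the quantity $\nu|\delta X|+|\delta Y|$ therefore grows at rate at most $\dot\nu/\nu+C\nu$. By \eqref{sig} the Jacobian is at most $CT^2e^{C\sigma}\le e^{C\rho^4}$. This improves \eqref{lip} for $\vartheta$. For $\theta^*$ it is improved by \eqref{grad} below.

Let $\mathfrak h=0$ up to time $t_n''$ and $\mathfrak h=e^{-\rho^4}$ afterwards. By Lemma \ref{vel}, \eqref{boot} and \eqref{Mstar}, the field $\tilde u=u_n-M^*x$ satisfies
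\begin{equation}\label{pert}
|\tilde u(x)-\tilde u(x')|\le CrJ|x-x'|+\mathfrak h\qquad\text{on }B_{3rh}.
\end{equation}
The field $\tilde u=u_{n+1}-M^*x$ satisfies the same bound on all of $\R^2$. In the frame of $\ee$, trajectories obey
\begin{equation}\label{frame}
\dot z_1=\dot\sigma z_1+O(J)z_2+\tilde u_1,\qquad\dot z_2=-\dot\sigma z_2+\tilde u_2 .
\end{equation}

We consider two families of trajectories. The first consists of the carriers of $\vartheta$ that have so far stayed in $B_{3rh}$. The second consists of the carriers of $\theta^*$; those created in (b) are prolonged back to $t_n$ as carriers of $\vartheta$. The origin belongs to both families.

Let $\delta$ be the difference of two trajectories of one family. In the variables $(\delta_1,r^{-1/2}\delta_2)$, the system \eqref{frame} is $\operatorname{diag}(\dot\sigma,-\dot\sigma)$ plus a perturbation. Apart from the term $\mathfrak h$, the size of that perturbation has time integral at most $CTr^{1/2}\le\rho^{-500}$. Also $|\dot\sigma|\le\dot\sigma+1/(50\tau)$. Gronwall's lemma and variation of constants then give, for $t'\le t$,
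\begin{equation}\label{two}
\begin{aligned}
|\delta(t')|&\le Cr^{-1/2}e^{\sigma(t)-\sigma(t')}\big(|\delta(t)|+\mathfrak h\big),\\
\delta_2(t')&=e^{\sigma(t)-\sigma(t')}\big(\delta_2(t)+O(\rho^{-500})|\delta(t)|+O(\mathfrak h)\big).
\end{aligned}
\end{equation}
Up to time $t_n''$ the same holds for tangent vectors. We draw four conclusions.

(i) Take $t'=t_n$. Two trajectories of one family that date from $t_n$ and have the same $z_1$ at time $t$ are within $Ch^*(t)+C\mathfrak h$ of each other. By Lemma \ref{noreturn} and the bound on the jumps, for $t\ge t_n'$,
\begin{equation}\label{mass}
\|\vartheta\|_{L^1(B_{r^3h/2})}\le\tfrac12e^{-\rho^3/2}.
\end{equation}
Before $t_n''$, the support of $\theta^*$ has measure at most $e^{-\rho^3}$. Afterwards it lies in $|z_2|\le3e^{-\rho^4}$. This is clear up to $t_{n+1}$, and then follows from Proposition \ref{grow} and Lemma \ref{noreturn} at level $n+1$.

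(ii) In particular, all new carriers created at or after $t_n''$ start in $|z_2|\le3e^{-\rho^4}$. Comparing with the origin in \eqref{two}, we see that for $t\ge t_n'$ both families satisfy
$$|z_2|\le\rho^{-499}|z_1|+Ce^{-\rho^3}.$$
By \eqref{pert}, \eqref{frame} and Lemma \ref{stretch}, $\frac d{dt}|z_1|\ge-|z_1|/(50\tau)$ whenever $|z_1|\ge R/2$. Together with Lemma \ref{noreturn}, this proves (G2) for both values of $R$. Condition (G1) holds by construction; at the restart we use that $\vartheta=\theta^*$ on the old rectangle. Condition (G3) follows from (i), Lemma \ref{vel} and $|M^*|\le CJ$. \emph{Thus Lemma \ref{gl} applies at level $n$.}

(iii) For $t\le t_n''$, let $\mathcal Y(x,t)$ be the value of $z_2$ at time $t_n$ along the trajectory through $x$. By \eqref{two}, $|\nabla\mathcal Y|\le Ce^\sigma$ on both families. Now $\theta^*$ is the initial profile of $\vartheta$ evaluated at $\mathcal Y$, times the cutoff $\chi_{20R_n}$ transported from time $t_n'$. By the first line of \eqref{two}, the gradient of this cutoff is at most $1/h^*$. So
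\begin{equation}\label{grad}
|\nabla\theta^*|\le Ca_{n+1}/h^*(t),\qquad t_n'\le t\le t_n'' .
\end{equation}

(iv) On the line $z_1=0$ at time $t_n''$, \eqref{two} shows that $\mathcal Y$ is one-to-one on the carriers in $B_{R_n}$, with $\partial_{z_2}\mathcal Y=e^\sigma(1+O(\rho^{-500}))$. By continuity these carriers fill an interval, which $\mathcal Y$ maps onto $|\mathcal Y|\le2h\rho^{-\gamma}$. Hence \eqref{prof} holds at level $n+1$ with
$$\kappa_{n+1}(Y)=\rho^\gamma\kappa_n\big(\mathcal Y(0,h^*(t_n'')Y)/h\big),$$
suitably extended outside that interval. The derivative of $\kappa_{n+1}$ is that of $\kappa_n$, at a corresponding point, times $1+O(\rho_n^{-500})$. These errors are summable, so all the $\kappa_n$ are admissible.

\begin{lemm}\label{flat}
The jump $S$ added to $\vartheta$ in (c) satisfies
$$\|S\|_\infty\le e^{-\rho^4+3\rho^3},\qquad\|\nabla S\|_\infty\le e^{\rho^4}.$$
\end{lemm}

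\begin{proof}
On $[t_n',t_n'']$ let $\Gamma=\ee\cdot\nabla\theta^*$. Since $\dot\ee=M^*\ee$ and $q_{n+1}=0$,
$$(\partial_t+u_{n+1}\cdot\nabla)\Gamma=-K\Gamma\cdot\nabla\theta^* .$$
By (i), the support of $\theta^*$ has measure less than $1$ and meets each line $z_1=\text{const}$ in a set of length at most $Ch^*$. Integrate \eqref{ker} over this support, splitting at the distances $h^*$ and $1/h^*$ in $z_1$. We obtain
$$\|K\Gamma\|_\infty\le Ch^*\rho^{4\gamma+4}\|\Gamma\|_\infty .$$
By \eqref{grad} and \eqref{par}, $\|\Gamma\|_\infty$ grows at rate at most $\eta J$. Therefore $\|\Gamma(t_n'')\|_\infty\le2\|\Gamma(t_n')\|_\infty\le2e^{2\rho^3}$.

Dividing by $|\ee(t_n'')|=h\rho^{-\gamma}e^{\rho^4}$ gives $|\partial_{z_1}\theta^*|\le e^{-\rho^4+3\rho^3}$. This is the first bound. The second follows from \eqref{grad}.
\end{proof}\section{Proof of Theorem \ref{main}}

\subsection{Closing the Estimates}

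Lemma \ref{gl} also applies at level $0$. There the masses are $O(h_1)$, so $M_1$ and all the velocities on $B_{100R_0}$ are $O(R_0^2)$. Conditions (G1)--(G3) are then immediate.

We now estimate $Q$ at level $n$. The function $W$ is generated by $\Theta+(1-\chi_{10R})(\vartheta-\theta^*)$. On $B_{9R}$, the scalar $\Theta$ and the part of $\vartheta$ outside $B_{r^3h/2}$ contribute at most $e^{C\rho}$ to $\nabla^4W$. By (i), the rest of $\vartheta$ and all of $\theta^*$ contribute at most $R^{-C}e^{-\rho^3/2}$.

The same bounds hold for $\partial_t\nabla^4W$. To see this, write the transport equations in divergence form and use that the velocities grow at most linearly. The jumps of $\nabla^4W$ during a gluing add up to at most $R^{-C}e^{-\rho^4/2}$. Since $W$ is even, $Q$ vanishes to fourth order at $0$. Therefore
$$\|\chi_{4R}Q\|_{C^4}\le e^{C\rho},\qquad\|\chi_{4R}Q\|_{C^3}+\|\partial_t(\chi_{4R}Q)\|_{C^3}\le Re^{C\rho}.$$

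For $0\le s<1$, let $[q]_s$ be $\sup_t\|q\|_{C^{3+s}(B_1)}$ plus the total variation in time of $q$ in $C^{2+s}(B_1)$. By interpolation and Lemma \ref{gl},
$$[\chi_{4R}Q+q^{\rm near}]_s\le R_n^{1-s}e^{C\rho_n}.$$
The translates that make up $q_n$ have disjoint supports. Those that meet $B_1$ move with speed at most $J_n$. Hence
$$[q_n]_s\le CJ_n\big(R_n^{1-s}e^{C\rho_n}+R_n^{-4}[q_{n+1}]_s\big).$$
Since $\prod_{i<j}CJ_iR_i^{-4}\le e^{\rho_j}$, we conclude that
\begin{equation}\label{qsum}
[q_n]_s\le\sum_{j\ge n}e^{-(1-s)\rho_j^2+C\rho_j}<\infty .
\end{equation}

With $s=0$ this gives $\|q_n\|_{C^3}\le R_n^{3/4}$. By \eqref{Mstar}, $|M_{n+1}|\le CJ_n$. By Lemma \ref{stretch}, $t-t_n\le\frac12\sum_{j\ge n}\tau_j\le\frac34\tau_n$. These bounds improve \eqref{boot}, and they hold immediately after each jump as well.

So the construction runs on a maximal interval $[0,T^*)$ with $T^*\le\tau_1$. Either $t_n\to T^*$, or only finitely many stages begin and the system of Section \ref{lwp} breaks down at $T^*$.

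\subsection{Loss of Regularity}

Fix $0<s<1$. By Lemma \ref{gl}, $\theta_{n-1}-\theta_n$ is constant on the rectangle of level $n-1$, and these rectangles are nested. Hence $\theta_0-\theta_n$ is constant on that rectangle. For $t\ge t_n$ the rectangle contains a full period of the support of $\theta_n$, with room to spare.

If $t_n\to T^*$, then \eqref{prof} gives $\|\theta_0(t_n)\|_{C^s}\ge ca_nh_n^{-s}\to\infty$.

In the other case, suppose that $\theta_0$ is bounded in $C^s$ up to $T^*$. By periodicity, so is every $\theta_n$ whose stage has begun. If one more level has been created, it is Lipschitz by \eqref{grad} and (d). The system can then be continued past $T^*$, a contradiction.

So in both cases $\theta_0$ is unbounded in $C^s$ as $t\to T^*$.

\subsection{The Force}

Let $\zeta=-m(|D|)^{-1}\Delta q_0$ and $\omega=\theta_0+\zeta$. Then $K\omega=u_0$, and between jumps
$$\omega_t+u_0\cdot\nabla\omega=\zeta_t+u_0\cdot\nabla\zeta .$$
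The function $q_0$ has fixed compact support, and $m(|D|)^{-1}$ has an integrable kernel. By \eqref{qsum}, $\zeta$ is bounded in $C^{1+s}\cap W^{1,1}$ and has bounded variation in $C^s\cap L^1$. By Lemma \ref{vel}, $u_0$ is bounded in $C^s$. So the right side belongs to $L^1([0,T^*];C^s\cap L^1)$ for every $s<1$.

Next we sum the jumps of $\theta_0$. Passing a jump from level $n$ down to level $0$ multiplies its $C^s$ norm by at most $e^{\rho_n}$. By Section \ref{strip} and Lemma \ref{flat}, the two jumps of stage $n$ have $C^s$ norms at most
$$e^{-(1-s)\rho_n^2+2\rho_n}\qquad\text{and}\qquad e^{-(1-s)\rho_n^4+4\rho_n^3}.$$
Put $\omega(0-)=0$, and let $\omega_i$ be the jumps of $\omega$, occurring at times $s_i$. These times accumulate at most at $T^*$, and $\sum\|\omega_i\|_{C^s\cap L^1}<\infty$ for every $s<1$.

It remains to spread each jump over a short interval. On $[s_i,s_i+\epsilon_i]$, subtract $(1-(t-s_i)/\epsilon_i)\,\omega_i$ from $\omega$. The new function is continuous in time and vanishes at $t=0$. The force acquires the term $\omega_i/\epsilon_i$ on that interval, together with transport terms. Since $\omega$ and $\omega_i$ lie in $C^2\cap W^{1,1}$ before $T^*$, the transport terms are bounded in $C^1\cap L^1$ independently of $\epsilon_i$. Choose $\epsilon_i$ so small that the intervals are disjoint and these terms have time integral at most $2^{-i}$.

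This proves (A) and (B). The final $\omega$ differs from $\theta_0$ by a function that is bounded in every $C^s$, $s<1$. So the first part of (C) holds. The second part follows from the estimate $\|\omega(t)\|_{C^s}\le\|f\|_{L^1C^s}\exp\int_0^t\|\nabla u\|_\infty$. \qed

\begin{thebibliography}{99}
\bibitem{A} V. I. Arnold, \emph{On an a priori estimate in the theory of hydrodynamical stability}, Izv. Vyssh. Uchebn. Zaved. Mat. 54 (1966), 3--5.
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{CCW} D. Chae, P. Constantin and J. Wu, \emph{Inviscid models generalizing the two-dimensional Euler and the surface quasi-geostrophic equations}, Arch. Ration. Mech. Anal. 202 (2011), 35--62.
\bibitem{Ch} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 517--542.
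\bibitem{CZ} X. Chen and Z. Zhang, \emph{Double exponential growth for the Euler equation on the whole plane}, arXiv:2611.11705.
\bibitem{CDLM} D. C\'ordoba, \'O. Dom\'inguez, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, \emph{Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime}, arXiv:2608.17192.
\bibitem{CM1} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.
\bibitem{CM2} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.
\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, \emph{Global well-posedness of slightly supercritical active scalar equations}, Anal. PDE 7 (2014), 43--72.
\bibitem{D} S. Denisov, \emph{Infinite superlinear growth of the gradient for the two-dimensional Euler equation}, Discrete Contin. Dyn. Syst. 23 (2009), 755--764.
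\bibitem{E} T. M. Elgindi, \emph{Osgood's lemma and some results on the slightly supercritical 2D Euler equations for incompressible flow}, Arch. Ration. Mech. Anal. 211 (2014), 965--990; arXiv:1308.1155.
\bibitem{K} Lord Kelvin, \emph{On a disturbing infinity in Lord Rayleigh's solution for waves in a plane vortex stratum}, Nature 23 (1880), 45--46.
\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016), 909--948.
\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014), 1205--1220.
\bibitem{MTXX} Q. Miao, C. Tan, L. Xue and Z. Xue, \emph{Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.
\bibitem{R} Lord Rayleigh, \emph{On the stability, or instability, of certain fluid motions}, Proc. London Math. Soc. 11 (1880), 57--70.
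\bibitem{TXX} C. Tan, L. Xue and Z. Xue, \emph{A revisit of patch solutions for the 2D Loglog-Euler type equation}, arXiv:2510.18759.
\bibitem{Z} A. Zlato\v s, \emph{Local regularity and finite time singularity for the generalized SQG equation on the half-plane}, arXiv preprint, 2023.
\end{thebibliography}

\end{document}
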